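# The exact Hölder regularity of solutions to complex Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal Hölder regularity for the complex $m$-Hessian equation in dimension $n$ with density in $L^p$, $p>n/m$. On every compact Kähler manifold, and for the Dirichlet problem on every smooth strongly $m$-pseudoconvex domain, the critical exponent is
$$\alpha_*=\min\Big\{2-\frac{2n}{mp},\ \frac2m\Big(1-\frac1p\Big)\Big\}.$$
For finite $p$ it is attained if and only if $p\ne\frac{n-1}{m-1}$. On compact Hermitian manifolds we obtain every exponent below $\alpha_*$.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$, let $2\le m\le n$, and write $dd^c=i\partial\bar\partial$. We study continuous $(\omega,m)$-subharmonic solutions of
$$(\omega+dd^cu)^m\wedge\omega^{n-m}=f\omega^n,\qquad 0\le f\in L^p,\quad f\not\equiv0,\quad \frac nm<p\le\infty. \tag{1.1}$$

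### Previous results

Continuous solutions were constructed by Dinew–Kołodziej [DK1] and Lu [Lu] on Kähler manifolds, and by Kołodziej–Nguyen [KN] on Hermitian manifolds. On rational homogeneous manifolds with an invariant metric, Lu proved Hölder continuity for every exponent
$$\alpha<\frac{2(mp-n)}{mnp+2mp-2n}.$$
Cheng–Xu [CX] treated Kähler metrics of nonnegative bisectional curvature. Recently Xu [Xu] proved Hölder continuity on all compact Hermitian manifolds, for
$$\alpha<\frac{2(mp-n)}{mnp+mp-n}. \tag{1.2}$$

For the Monge–Ampère equation ($m=n$), Hölder continuity is due to Kołodziej [K2]. In that case (1.2) is the range $\alpha<2/(1+np')$ of [D+, LPT], where $p'=p/(p-1)$. The preprint [MA] uses the twisted Kähler–Ricci flow to show that, for $m=n$ and $\omega$ Kähler, the supremum of the exponents admitting a uniform estimate is $2/(np')$.

Hölder estimates for the Dirichlet problem are found in [GKZ, BKPZ, DP] for $m=n$ and in [N1, Ch] for $m<n$.

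### New results

Put
$$\alpha_*=\alpha_*(p)=\min\Big\{2-\frac{2n}{mp},\ \frac2m\Big(1-\frac1p\Big)\Big\},\qquad p_c=\frac{n-1}{m-1}.$$
The first entry is the smaller one for $p<p_c$, and the second for $p>p_c$.

We exclude the single pair $(m,p)=(2,\infty)$, so that $0<\alpha_*<1$. For that pair, our results for finite $p$ give every exponent below $1$; we do not decide the Lipschitz endpoint.

**Theorem A.** *Let $u$ be a continuous $(\omega,m)$-subharmonic solution of (1.1) with $\sup u=0$. Suppose that either*

*(a) $0<\alpha<\alpha_*$; or*

*(b) $\alpha=\alpha_*$, $p\neq p_c$, and $\omega$ is Kähler.*

*Then $\|u\|_{C^\alpha(X)}\le C$, where $C$ depends only on $X,\omega,m,p,\alpha$ and an upper bound for $\|f\|_p$.*

Let $\beta=dd^c|z|^2$. A bounded smooth domain $\Omega\subset\mathbb C^n$ is *strongly $m$-pseudoconvex* if it has a smooth defining function that is strictly $m$-subharmonic on $\overline\Omega$. Below, $C^{2\alpha}$ means $C^{0,2\alpha}$ if $2\alpha\le1$ and $C^{1,2\alpha-1}$ otherwise.

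**Theorem B.** *Let $\Omega$ be strongly $m$-pseudoconvex. Suppose that $0<\alpha<\alpha_*$, or that $\alpha=\alpha_*$ and $p\ne p_c$. If $0\le f\in L^p(\Omega)$ and $\varphi\in C^{2\alpha}(\partial\Omega)$, then the continuous $m$-subharmonic solution of*
$$(dd^cu)^m\wedge\beta^{n-m}=f\beta^n,\qquad u|_{\partial\Omega}=\varphi$$
*belongs to $C^\alpha(\overline\Omega)$. Its norm is bounded in terms of $\Omega,m,p,\alpha,\|f\|_p$ and $\|\varphi\|_{C^{2\alpha}}$.*

**Theorem C.** *Suppose that $\alpha_*<\gamma<1$, or that $\gamma=\alpha_*$ and $p=p_c$. On every compact Kähler manifold there is a continuous solution of (1.1), with $f\in L^p$, that is not in $C^\gamma$. The same holds on every domain as in Theorem B, with smooth boundary values.*

For example, if $m\ge3$ and $X$ is Kähler, a bounded density has a $C^{2/m}$ potential in every dimension, and this is optimal. By comparison, (1.2) gives exponents below $2/(n+1)$. Theorem A also applies to Lu's equation with right-hand side $F(x,u)$, since $F(\cdot,u)\le F(\cdot,\max u)$.

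To our knowledge, the sharp exponent was not known for any $2\le m<n$. For $m=n$, the new statements are the endpoint $C^{2/(np')}$, the Hermitian case and Theorem B.

### Method

The usual argument applies a stability estimate to a regularization $v$ of $u$ at scale $\delta$, using that $v-u$ is small in $L^1$. We use a different property: wherever $v-u\gtrsim\varepsilon$, our $v$ has Laplacian $\gtrsim\varepsilon\delta^{-2}$.

Section 3 shows that this forces $\|f\|_p\gtrsim\varepsilon^m\delta^{-m\alpha}$. As in [DK1, GPT], we compare with auxiliary Monge–Ampère equations. For the endpoint we solve them in dimension $n-1$, on projections of level sets.

Section 4 constructs such a $v$ on any compact Hermitian manifold by solving a nonlinear resolvent equation. To estimate it we combine the Hou–Ma–Wu computation with a Liouville theorem, as Xu [Xu] does for a different regularization.

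## 2. Preliminaries

For a real $(1,1)$-form $A$, let $\sigma_k(A)$ be the elementary symmetric functions of its eigenvalues with respect to $\omega$. Put
$$\operatorname{tr}A=\sigma_1(A),\qquad H(A)=\frac{A^m\wedge\omega^{n-m}}{\omega^n}=\frac{\sigma_m(A)}{\binom nm},\qquad \Phi=H^{1/m}.$$
We write $\omega_v=\omega+dd^cv$ and $\Delta v=\operatorname{tr}dd^cv$. The Hölder seminorm is denoted $[\,\cdot\,]_\alpha$.

Let $\Gamma_m=\{\sigma_1,\dots,\sigma_m>0\}$. Forms in $\overline\Gamma_m$ are called *$m$-positive*. We use the following standard facts [G, B].

- The cone $\overline\Gamma_m$ is convex and contains the nonnegative forms.
- Gårding's inequality: $A_1\wedge\dots\wedge A_m\wedge\omega^{n-m}\ge0$ for $A_i\in\overline\Gamma_m$.
- On $\Gamma_m$, the function $\Phi$ is concave and has positive derivative in each eigenvalue.
- On $\overline\Gamma_m$ we have $\Phi(A)\le\operatorname{tr}A$. Since $\sigma_2\geq0$ there, also $|A|\le\operatorname{tr}A$.

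**Lemma 2.1.** *Let $A$ be $m$-positive, and let $B\ge0$ have eigenvalues $\mu_1\ge\dots\ge\mu_n$. There is $c=c(n,m)>0$ such that the following hold.*

1. *If $\mu_n\ge1$ and $n/m<q\le\infty$, then*
$$H(A+B)\ge c\,(\operatorname{tr}A)^{m\alpha_*(q)/2}(\mu_1\cdots\mu_n)^{1/q}.$$
2. *If $B$ has a unit null vector $e$ with $|A(e,\bar e)|\ge\theta\operatorname{tr}A$, where $\theta>0$, then*
$$H(A+B)\ge c\,\theta^2\operatorname{tr}A\,(\mu_1\cdots\mu_{n-1})^{1/p_c}.$$

*Proof.* Diagonalize $B$ in an orthonormal basis $(e_j)$, with $e_n=e$ in case 2. Let $a_j$ be the diagonal entries of $A$, and put $s_I=\sum_{j\notin I}a_j$.

Apply Gårding's inequality to $A$ and the forms $ie_j^*\wedge\bar e_j^*$. It gives $s_I\ge0$ for $|I|=m-1$. For $|J|=m-2$, it shows that $A$ restricted to $\operatorname{span}(e_j)_{j\notin J}$ has $\sigma_2\ge0$, so
$$\sum_{j\notin J}a_j^2\le s_J^2. \tag{2.1}$$
Expanding $(A+B)^m$ and discarding nonnegative terms gives
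$$\sigma_m(A+B)\ge\mu_1\cdots\mu_m+\sum_{|I|=m-1}s_I\prod_{i\in I}\mu_i. \tag{2.2}$$

(1) Put $b=\sum_{j>m}a_j$ and $t_i=a_i+b\ge0$ for $i\le m$. With $J=\{3,\dots,m\}$, (2.1) gives $b^2\le2t_1t_2$. Hence
$$\operatorname{tr}A=\sum t_i-(m-1)b\le m\sum t_i.$$
By (2.2), $\sigma_m(A+B)\ge\nu P$, where $\nu=\mu_1+\frac1m\operatorname{tr}A$ and $P=\mu_2\cdots\mu_m$. We have $\mu_1\cdots\mu_n\le\nu P^{p_c}$ and $1\le P\le\nu^{m-1}$. Therefore
$$\frac{\nu P}{(\mu_1\cdots\mu_n)^{1/q}}\ge\nu^{1-1/q}P^{1-p_c/q}\ge\min\{\nu^{1-1/q},\nu^{m-n/q}\}=\nu^{m\alpha_*(q)/2}.$$

(2) Take $I=\{1,\dots,m-1\}$ and $J=\{1,\dots,m-2\}$. By (2.1),
$$a_n^2\le s_I(2a_{m-1}+s_I)\le(n+2)s_I\operatorname{tr}A.$$
Now use (2.2) and $\mu_1\cdots\mu_{m-1}\ge(\mu_1\cdots\mu_{n-1})^{1/p_c}$. ∎

We use the following result of Caffarelli–Kohn–Nirenberg–Spruck [CKNS] and Kołodziej [K1].

**(K)** *Let $g>0$ be smooth on a closed ball in $\mathbb C^d$, and let $s>1$. There is a smooth plurisubharmonic (psh) function $\psi$, zero on the boundary, with $\det(\psi_{j\bar k})=g$ and $\|\psi\|_\infty\le C\|g\|_s^{1/d}$. Here $C$ depends only on $d$, $s$ and the radius.*

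**Lemma 2.2.** *Let $Z$ be a compact subset of a ball of radius $\ell$ in $\mathbb C^d$, with volume $|Z|\le\zeta$, where $\zeta>0$. Let $0<\tau\le1$. There is a smooth psh function $\psi$ on the ball with $-1\le\psi\le0$ and*
$$\det(\psi_{j\bar k})\ge c(d,\tau)\,\zeta^{\tau-1}\ell^{-2d\tau}\quad\text{on }Z.$$

*Proof.* By scaling, assume that the ball is the unit ball. For $\tau=1$ take $|z|^2-1$. Otherwise apply (K) to a smooth positive $g\ge\mathbf 1_Z$ with $\|g\|_{1/(1-\tau)}\le2\zeta^{1-\tau}$, and divide the solution by its sup norm. ∎

**Lemma 2.3.** *Let $y:[1,3]\to(0,\infty)$ be nonincreasing, let $N>0$, and let $0<\gamma\neq1$. If*
$$y(t)\le C_0N(t-s)^{-C_0}y(s)^\gamma\qquad(1\le s<t\le3),$$
*then $y(2)^{1-\gamma}\le C(C_0,\gamma)N$.*

*Proof.* If $\gamma<1$, put $y_k=y(1+2^{-k})$. This sequence is bounded, and $y_k\le C^{k+1}Ny_{k+1}^\gamma$. Iterating gives $y_0\le CN^{1/(1-\gamma)}$.

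If $\gamma>1$, put $z_k=Ny(3-2^{-k})^{\gamma-1}$. Then $z_{k+1}\le C^{k+1}z_k^\gamma$. If $z_0$ were below a constant depending on $C$ and $\gamma$, then $z_k\to0$, contradicting $y(3)>0$. ∎

## 3. The local estimate

**Proposition 3.1.** *Let $K\ge1$ and $\delta>0$. Let $U\subset\{|z|<K\}\subset\mathbb C^n$ be open, with a smooth Hermitian metric $K^{-1}\beta\le\omega\le K\beta$. Let $w\in C^\infty(U)\cap C(\overline U)$, and let $A$ be a smooth real $(1,1)$-form on $U$. Assume that*

- *$w\le0$ on $\partial U$ and $\max w\ge K^{-1}$;*
- *$A$ and $A-dd^cw$ are $m$-positive, and $\operatorname{tr}A\ge K^{-1}\delta^{-2}$ on $U$.*

*Suppose that either*

*(a) $0<\alpha<\alpha_*$; or*

*(b) $\alpha=\alpha_*$, $p\ne p_c$, $d\omega=dA=0$, and $[w]_\alpha\le K\delta^{-\alpha}$ on $\overline U$.*

*Then $F=H(A-dd^cw)$ satisfies*
$$\|F\|_{L^p(U)}\ge c\,\delta^{-m\alpha},\qquad c=c(n,m,p,\alpha,K)>0.$$

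*Proof.* Multiplying $w$ and $A$ by $4K$ and enlarging $K$, we may assume that $w(x_0)\ge4$ for some $x_0$. We may also assume $\|F\|_p<\infty$.

**Case (a).** Choose $q\in(n/m,p)$ with $\alpha_*(q)=\alpha$, and take any $M>\|F\|_p$. Choose a smooth $g>0$ on $\{|z|\le K\}$ such that $g\ge(F/M)^q$ on the compact set $\{w\ge1\}$ and $\|g\|_{\min(2,p/q)}\le C$.

Let $\psi_0$ be given by (K), and put $\psi=K(\psi_0+|z|^2)$. Then $dd^c\psi\ge\omega$ and $(dd^c\psi)^n\ge g\omega^n$. Moreover $c_1\operatorname{osc}\psi\le1$ for a controlled constant $c_1>0$.

The function $w+c_1\psi$ attains its maximum over $\overline U$ at a point $x\in U$ with $w(x)\ge3$. There $A-dd^cw\ge A+c_1dd^c\psi$, so Lemma 2.1(1) gives
$$Mg(x)^{1/q}\ge F(x)\ge c\,\delta^{-m\alpha}g(x)^{1/q}.$$
This proves (a). Taking $\psi=K|z|^2$ and $q=\infty$ proves (b) for $p=\infty$ in the same way.

**Case (b), $p<\infty$.** For $1\le s\le3$, let $D_s\Subset U$ be the connected component of $\{w>s\}$ containing $x_0$. Let $V(s)>0$ be its volume. Fix $1\le s<s+2h\le3$, and put $r=\delta(h/K)^{1/\alpha}$.

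*Step 1: the shape of the level sets.* Let $x\in\overline D_{s+h}$. The Hölder bound gives $w>s$ on $B(x,r)\cap\overline U$. This ball therefore misses $\partial U$, and
$$B(x,r)\subset D_s\qquad(x\in\overline D_{s+h}). \tag{3.1}$$
For a unit vector $e$, let $\pi_e$ be the Euclidean projection onto the complex hyperplane $e^\perp$. By (3.1) and Fubini's theorem,
$$|\pi_e(\overline D_{s+h})|\le V(s)/r^2.$$

Suppose that $D_{s+h}$ contains a point at distance $2kr$ from $x_0$. By connectedness it contains points at distances $0,2r,\dots,2kr$. Their $r$-balls are disjoint and lie in $D_s$. It follows that $\overline D_{s+h}\subset B(x_0,\ell)$ for either of the choices
$$\ell=CV(s)r^{1-2n},\qquad \ell=2K. \tag{3.2}$$

*Step 2: a barrier built from functions of $n-1$ variables.* Fix a finite set $E$ of unit vectors such that a Hermitian form is determined by its values $A(e,\bar e)$, $e\in E$. At each point of $U$, some $e\in E$ then satisfies
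$$|A(e,\bar e)|\ge c|e|_\omega^2\operatorname{tr}A.$$

Let $0<\tau\le1$. Apply Lemma 2.2 in $e^\perp$ to $\pi_e(\overline D_{s+h})$. We get a psh function $-1\le\psi_e\le0$ whose complex Hessian determinant on that set is at least $cG$, where
$$G=(V(s)/r^2)^{\tau-1}\ell^{-(2n-2)\tau}.$$
Let $\Psi$ be the average of the functions $\psi_e\circ\pi_e$, $e\in E$. Since $e$ is a null vector of $dd^c(\psi_e\circ\pi_e)$, Lemma 2.1(2) gives
$$H(A+h\,dd^c\Psi)\ge c\,h^{m-1}\delta^{-2}G^{1/p_c}\quad\text{on }D_{s+h}. \tag{3.3}$$

*Step 3: comparison.* Put
$$W=w-s-h+h\Psi,\qquad A_1=A+h\,dd^c\Psi,\qquad A_2=A-dd^cw=A_1-dd^cW.$$
Then $W\le0$ on $\partial D_{s+h}$ and $W>0$ on $D_{s+2h}$. The form $T=\sum_{j=0}^{m-1}A_1^j\wedge A_2^{m-1-j}\wedge\omega^{n-m}$ is closed.

Let $\chi$ be smooth, nondecreasing, and zero near $(-\infty,0]$. By Stokes' theorem and Gårding's inequality,
$$\int_{D_{s+h}}\chi(W)(A_2^m-A_1^m)\wedge\omega^{n-m}=\int_{D_{s+h}}\chi'(W)\,i\partial W\wedge\bar\partial W\wedge T\ge0.$$
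Letting $\chi\uparrow\mathbf 1_{(0,\infty)}$, we get $\int_{D_{s+2h}}H(A_1)\omega^n\le\int_{D_s}F\omega^n$. With (3.3) and Hölder's inequality, this gives
$$V(s+2h)\le Ch^{1-m}\delta^2\|F\|_p\,V(s)^{1-1/p}\,G^{-1/p_c}. \tag{3.4}$$

*Step 4: iteration.* Put $N=\delta^{m\alpha}\|F\|_p$. We must show $N\ge c$.

Suppose first that $p<p_c$, so $m\alpha=2m-2n/p$. Put $y=\delta^{-2n}V$ and use the first choice in (3.2). Then (3.4) becomes
$$y(s+2h)\le Ch^{-C}Ny(s)^\gamma,\qquad \gamma=1-\frac1p+\frac{1+(2n-3)\tau}{p_c}.$$
For small $\tau$ we have $\gamma<1$. By (3.1), $y(2)\ge c$. Lemma 2.3 now gives $N\ge c$.

Suppose next that $p>p_c$, so $m\alpha=2-2/p$. Put $y=\delta^{-2}V$ and $\ell=2K$. Then (3.4) becomes
$$y(s+2h)\le Ch^{-C}Ny(s)^\gamma,\qquad \gamma=1-\frac1p+\frac{1-\tau}{p_c}.$$
Here $\gamma<1$ for $\tau=1$, and $\gamma>1$ for a fixed small $\tau$. For one of these two choices, $y(2)^{1-\gamma}\ge1$. Lemma 2.3 again gives $N\ge c$. ∎

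## 4. A nonlinear resolvent

In this section $(X,\omega)$ is any compact connected Hermitian manifold.

**Proposition 4.1.** *Let $u\in C^\infty(X)$ satisfy $\omega_u\in\Gamma_m$ and $-R\le u\le0$. For each $t\in(0,1]$ there is $v\in C^\infty(X)$ with $\omega_v\in\Gamma_m$ such that*
$$|v|\le C,\qquad v\ge u-Rt, \tag{4.1}$$
$$v-u\le t(1+2\operatorname{tr}\omega_v), \tag{4.2}$$
$$\operatorname{tr}\omega_v\le C\big(1+t^{-1}\|v-u\|_\infty\big). \tag{4.3}$$
*The constant $C$ depends only on $X,\omega,m,R$.*

We first prove a second order estimate. The computation follows Hou–Ma–Wu [HMW] and Székelyhidi [Sz]. We include it because the equation holds only on part of $X$, and because we need uniformity in $\eta$ and $\Lambda$.

**Lemma 4.2.** *Let $v\in C^\infty(X)$ satisfy $\omega_v\in\Gamma_m$ and $|v|\le R$. Let $\Lambda\ge1$ and $0<\eta\le\frac12$ be constants. Suppose that $\Phi(\omega_v)=\eta$ on $\{\operatorname{tr}\omega_v>\Lambda\}$. Then $\operatorname{tr}\omega_v\le C(X,\omega,m,R)\Lambda$.*

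*Proof.* Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $g=\omega_v$, and put $K=\Lambda+\sup|\partial v|^2$.

*Step 1: $\lambda_1\le CK$.* For a constant $D\ge1$ to be chosen, put
$$\phi(s)=-\tfrac13\log(2K-s),\qquad \psi(s)=\tfrac12(D+R-s)^2.$$
On $[0,K]$ and $[-R,R]$ respectively, these functions satisfy
$$\tfrac1{6K}\le\phi'\le\tfrac1{3K},\quad \phi''=3\phi'^2,\qquad D\le-\psi'\le D+2R,\quad \psi''=1.$$
Let $x$ be a maximum point of $\log\lambda_1+\phi(|\partial v|^2)+\psi(v)$. The last two terms have bounded oscillation, so it suffices to prove $\lambda_1(x)\le CK$. We may assume $\lambda_1(x)>K$. Then $\Phi(g)=\eta$ near $x$.

Choose holomorphic coordinates in which, at $x$,
$$\omega_{j\bar k}=\delta_{jk},\qquad g_{j\bar k}=\lambda_j\delta_{jk},\qquad \partial_1\omega_{j\bar k}=0\quad\text{for all }j,k.$$
The last condition can be arranged for any Hermitian metric: the change $z_k\mapsto z_k+\frac12\sum c^k_{ij}z_iz_j$, with $c^k_{ij}=c^k_{ji}$, adds $c^k_{1j}$ to $\partial_1\omega_{j\bar k}(x)$. The derivatives of $\omega$ in these coordinates are uniformly bounded.

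At $x$, write
$$\Phi_k=\frac{\partial\Phi}{\partial\lambda_k},\qquad \mathcal F=\sum\Phi_k,\qquad \Sigma=\sum\Phi_k\lambda_k^2,\qquad \mathcal L=\sum\Phi_k\partial_k\partial_{\bar k}.$$
By concavity and homogeneity, $\Phi_1\le\dots\le\Phi_n$ and $\mathcal F\ge1$. Hence $\mathcal Lv=\eta-\mathcal F\le-\mathcal F/2$. Until $D$ is chosen, constants $C$ are independent of $D$.

Differentiating $\Phi(\omega^{-1/2}g\,\omega^{-1/2})=\eta$ once gives $|\mathcal Lv_j|\le C\sum_k\Phi_k(1+|\lambda_k|)$. Put $S_k=\sum_j(|v_{jk}|^2+|v_{j\bar k}|^2)$, so that $S_k\ge(\lambda_k-1)^2$. Then
$$\mathcal L|\partial v|^2\ge\sum_k\Phi_k\big(S_k-C\sqrt{KS_k}-CK\big)\ge\tfrac12\Sigma-CK\mathcal F.$$

Applying $\partial_1\partial_{\bar1}$ to the equation and using concavity gives
$$\sum_k\Phi_k\,\partial_1\partial_{\bar1}g_{k\bar k}\ge\sum_{\lambda_k<\lambda_1}\frac{\Phi_k-\Phi_1}{\lambda_1-\lambda_k}|\partial_1g_{k\bar1}|^2-C\lambda_1\mathcal F.$$
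Since $g=\omega+dd^cv$, we have $\partial_1\partial_{\bar1}g_{k\bar k}=\partial_k\partial_{\bar k}g_{1\bar1}+O(1)$ and $\partial_1g_{k\bar1}=\partial_kg_{1\bar1}+O(1)$. Put
$$\xi_k=\frac{\partial_kg_{1\bar1}}{\lambda_1},\quad a_k=\phi'\,\partial_k|\partial v|^2,\quad N_k=\frac{\lambda_1(\Phi_k-\Phi_1)}{\lambda_1-\lambda_k},\quad \theta=\frac1{3(D+2R)^2},$$
with $N_k=0$ when $\lambda_k=\lambda_1$.

The smooth function $\log(g_{1\bar1}/\omega_{1\bar1})+\phi(|\partial v|^2)+\psi(v)$ also has a local maximum at $x$. Its first derivatives give $\xi_k=-a_k-\psi'v_k+O(1)$, so
$$|\xi_k|^2\le3|a_k|^2+\theta^{-1}|v_k|^2+C. \tag{4.4}$$
Applying $\mathcal L$ to it gives
$$0\ge\sum_kE_k+\frac{\Sigma}{12K}+\Big(\frac D2-C\Big)\mathcal F, \tag{4.5}$$
where
$$E_k=N_k\big|\xi_k+O(\lambda_1^{-1})\big|^2+\Phi_k\big(3|a_k|^2+|v_k|^2-|\xi_k|^2\big).$$

Suppose that $N_k\ge(1-\theta/2)\Phi_k$. We may assume $\lambda_1$ is large in terms of $\theta$. The first term of $E_k$ is then at least $\Phi_k((1-\theta)|\xi_k|^2-1)$. By (4.4), $E_k\ge-C\Phi_k$.

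For every other $k$ we have $\lambda_1(\Phi_k-\Phi_1)\le(1-\theta/2)\Phi_k(\lambda_1-\lambda_k)$, and so
$$\tfrac\theta2\Phi_k\lambda_1\le\Phi_1\lambda_1+\Phi_k|\lambda_k|.$$
Thus $\Phi_1\ge\theta\Phi_k/4$ or $|\lambda_k|\ge\theta\lambda_1/4$. In both cases $\Phi_k\lambda_1^2\le16\theta^{-2}\Sigma$. By (4.4),
$$E_k\ge-\theta^{-1}K\Phi_k-C\Phi_k\ge-\frac{16K}{\theta^3\lambda_1^2}\Sigma-C\Phi_k.$$

Now choose $D$ large enough to absorb all the terms $C\mathcal F$. Then (4.5) gives $\lambda_1^2\le192\,n\theta^{-3}K^2$.

*Step 2: $\sup|\partial v|^2\le C\Lambda$.* If not, there are $v_j,\Lambda_j,\eta_j$ as in the statement with $G_j=\sup|\partial v_j|$ and $G_j^2/\Lambda_j\to\infty$. Let the supremum be attained at $x_j$. Pass to a subsequence along which $x_j$ converges, and take coordinates with $\omega=\beta$ at the limit.

Put $\tilde v_j(z)=v_j(x_j+z/G_j)$. These functions and their gradients are uniformly bounded. By Step 1, so are their complex Hessians. A subsequence therefore converges in $C^1_{\rm loc}$ to a bounded, Lipschitz, nonconstant function $\tilde v$ on $\mathbb C^n$.

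We have $\Phi(\omega_{v_j})\le\Lambda_j=o(G_j^2)$ everywhere. Hence the distance from $dd^c\tilde v_j$ to $\partial\Gamma_m$ tends to zero locally uniformly. It follows that $C^2$ functions touching $\tilde v$ from above have complex Hessian in $\overline\Gamma_m$ at the contact point, and those touching from below have complex Hessian outside $\Gamma_m$.

A bounded Lipschitz function on $\mathbb C^n$ with these two properties is constant. This is the Liouville theorem of Dinew–Kołodziej [DK2], in the form [Sz, Theorem 20]. We have reached a contradiction. ∎

*Proof of Proposition 4.1.* Fix a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,0]$, $\Theta'>0$ on $(0,\infty)$, and $\Theta(s)\ge s-1$. We solve
$$\Phi(\omega_v)=\frac t2+\Theta\Big(\frac{v-u}t-\operatorname{tr}\omega_v\Big),\qquad \omega_v\in\Gamma_m. \tag{4.6}$$

*Estimates.* Let $v$ be a smooth solution. Define $s_0\in(0,2]$ by $\Theta(s_0)=1-t/2$, and put $b=t(n+s_0)$.

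At a maximum of $v$ we have $\omega_v\le\omega$, so (4.6) gives $v-u\le b$ there. At a minimum we have $\omega_v\ge\omega$, so the argument of $\Theta$ is at least $s_0$ and $v-u\ge b$. Thus $-R\le v\le n+2$.

At a minimum point $x$ of $v-(1-t)u$ we have $\omega_v\ge(1-t)\omega_u+t\omega$, so $\Phi(\omega_v)\ge t$. The argument of $\Theta$ is then positive, and hence $v(x)>u(x)$. It follows that $v-(1-t)u\ge tu(x)\ge-Rt$ on $X$. Since $u\le0$, this proves (4.1).

Inequality (4.2) follows from $\Theta(s)\ge s-1$ and $\Phi\le\operatorname{tr}$.

The $\Theta$ term vanishes wherever $\operatorname{tr}\omega_v>\Lambda:=1+t^{-1}\|v-u\|_\infty$. So Lemma 4.2 gives (4.3).

*Existence.* Fix $t$, and replace $u$ by $au$ with $0\le a\le1$. For $a=0$, the constant $b$ is a solution.

The linearized operator is elliptic, with zeroth order coefficient $-\Theta'/t\le0$. This coefficient is negative at a minimum point of $v$. By the strong maximum principle the operator is injective, and since it has index zero it is invertible. So the set of solvable $a$ is open.

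The estimates above bound $v$ in $C^1$, uniformly in $a$. They also keep $\omega_v$ in the compact convex subset $\{\Phi\ge t/2,\ \operatorname{tr}\le C_t\}$ of $\Gamma_m$. On this set the operator
$$(M,x)\longmapsto\Phi(M)-\Theta\big(t^{-1}(v-au)(x)-\operatorname{tr}M\big)$$
is concave and uniformly elliptic in $M$, and uniformly Lipschitz in $x$. The Evans–Krylov theorem, in the form [TWWY, Theorem 1.2], gives a uniform $C^{2,\gamma}$ bound for some $\gamma>0$. Schauder estimates bound all higher derivatives. So the set of solvable $a$ is also closed. ∎

## 5. Proof of Theorem A

*Reduction to smooth solutions.* We use two known facts; see [KN] for $m<n$, and [N2] and its references for $m=n$.

- A smooth solution of (1.1) with $\omega_u\in\Gamma_m$ has oscillation bounded in terms of $\|f\|_p$.
- Let smooth $g_j>0$ converge to $g\not\equiv0$ in $L^q$, for some $q>n/m$. Then the equations $H(\omega_{u_j})=e^{u_j}g_j$ have smooth solutions with $\omega_{u_j}\in\Gamma_m$. These converge uniformly to the unique continuous solution of the limiting equation.

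Apply the second fact to positive mollifications of $g=e^{-u}f$. Then $u_j\to u$ uniformly and $\limsup\|e^{u_j}g_j\|_p\le\|f\|_p$. We may therefore assume that $u$ is smooth, $\omega_u\in\Gamma_m$, and $-R\le u\le0$ with $R$ controlled.

*Step 1: dyadic decomposition.* Let $v_j$ be given by Proposition 4.1 with $t=4^{-j}$, and put
$$S=1+\sup_{j\ge0}2^{j\alpha}\|v_j-u\|_\infty.$$
At a maximum of $v_j-u$ we have $\operatorname{tr}\omega_{v_j}\le\operatorname{tr}\omega_u$. So (4.1) and (4.2) show that $S<\infty$.

By (4.3), the differences $d_j=v_{j+1}-v_j$ satisfy
$$|d_j|\le2S2^{-j\alpha},\qquad |\Delta d_j|\le CS2^{j(2-\alpha)}.$$
The interior gradient estimate on balls of radius comparable to $2^{-j}$ gives $|\nabla d_j|\le CS2^{j(1-\alpha)}$. Similarly $|\nabla v_0|\le CS$. Since $\sum_j\min\{2^{-j\alpha},2^{j(1-\alpha)}r\}\le Cr^\alpha$, we obtain
$$[u]_\alpha+\sup_j[v_j]_\alpha\le CS. \tag{5.1}$$
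It remains to bound $S$. We may assume $S>16+2R$.

*Step 2: the worst scale.* Choose $j$ with $2^{j\alpha}\|v_j-u\|_\infty\ge S/2$. Write $v=v_j$, $\delta=2^{-j}$ and $M=\max(v-u)$. By (4.1), $M=\|v-u\|_\infty$, so
$$M\ge S\delta^\alpha/2\ge8\delta^2.$$
Let $C_1\ge1$ be a controlled bound for $|v|$ and $M$. Put
$$\varepsilon=\frac M{4C_1}\le\frac14,\qquad h=(1-\varepsilon)v-u.$$
Then $|h-(v-u)|\le M/4$.

Let $x_0$ be a maximum point of $h$. Take a coordinate ball $\{|z|<1\}$ centered at $x_0$ on which $\kappa\beta\le\omega\le\kappa^{-1}\beta$, where $\kappa\in(0,1]$ depends only on $(X,\omega)$. On this ball define
$$w=\frac{h-h(x_0)}\varepsilon+\kappa\Big(\frac14-|z|^2\Big),\qquad A=\frac{1-\varepsilon}\varepsilon\,\omega_v+\omega-\kappa\beta,\qquad U=\{w>0\}.$$
Then $U\subset\{|z|<1/2\}$ and $w(x_0)=\kappa/4$. The form $A$ is $m$-positive, and
$$A-dd^cw=\omega_u/\varepsilon.$$

On $U$ we have $h\ge h(x_0)-\varepsilon\ge M/2$, and hence $v-u\ge M/4$. By (4.2), $\operatorname{tr}\omega_v\ge M/(16\delta^2)$ there. Therefore $\operatorname{tr}A\ge c\delta^{-2}$ on $U$.

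By (5.1), $[w]_\alpha\le CS/\varepsilon+C\le C\delta^{-\alpha}$. If $\omega$ is Kähler, then $A$ is closed. Proposition 3.1 thus applies in both cases of the theorem, and gives
$$\varepsilon^{-m}\|f\|_p\ge c\,\delta^{-m\alpha}.$$
Since $\varepsilon\ge cS\delta^\alpha$, we conclude that $S^m\le C\|f\|_p$. ∎

## 6. Proof of Theorem B

Here $\omega=\beta$. For smooth data with $f>0$, the solution is smooth on $\overline\Omega$ [CKNS, Li]. Solutions converge uniformly when the boundary values converge uniformly and the densities converge in some $L^q$, $q>n/m$ [K1, DK1]. It therefore suffices to prove the estimate for $u\in C^\infty(\overline\Omega)$.

Scale the defining function $\rho$ so that $\rho-|z|^2$ is $m$-subharmonic. Let $d(z)=\operatorname{dist}(z,\partial\Omega)$, which is comparable to $|\rho(z)|$.

*Boundary oscillation.* For $\xi\in\partial\Omega$ choose an affine function $l_\xi$, with controlled coefficients, such that $|\varphi-l_\xi|\le C_2|z-\xi|^{2\alpha}$ on $\partial\Omega$. The function
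$$b_\xi=-C_2(|z-\xi|^2-\rho)^\alpha$$
is smooth and $m$-subharmonic in $\Omega$, and has controlled norm in $C^\alpha(\overline\Omega)$.

The maximum principle for subharmonic functions gives $u\le l_\xi-b_\xi$. Also $h_\xi:=l_\xi+b_\xi\le u$ on $\partial\Omega$. Hence
$$L=\sup_{\xi\in\partial\Omega}\ \sup_\Omega\frac{(h_\xi-u)_+}{|\rho|^\alpha}$$
is finite, and
$$|u(z)-u(\xi)|\le C(1+L)|z-\xi|^\alpha\qquad(z\in\overline\Omega,\ \xi\in\partial\Omega). \tag{6.1}$$

*Interior oscillation.* Let $u_r(x)\ge u(x)$ be the mean of $u$ over $B(x,r)$, and put
$$S=\sup_{0<r\le d(x)}r^{-\alpha}(u_r(x)-u(x))<\infty.$$
We claim that
$$[u]_\alpha\le C(1+L+S). \tag{6.2}$$
Given $x,y$, put $r=Q|x-y|$ with $Q\ge1$. If $d(x)\le2r$, then (6.1) gives $|u(x)-u(y)|\le C(1+L)r^\alpha$.

Otherwise the segment $[x,y]$ lies in $\{d>r\}$, where $|\nabla u_r|\le C_n[u]_\alpha r^{\alpha-1}$. Then
$$|u(x)-u(y)|\le\big(SQ^\alpha+C_nQ^{\alpha-1}[u]_\alpha\big)|x-y|^\alpha.$$
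Choosing $Q$ with $C_nQ^{\alpha-1}\le\frac12$ proves (6.2).

By (6.1), $u_r-u\le C_3(1+L)r^\alpha$ on $\{d=r\}$, for a controlled constant $C_3\geq1$. We distinguish two cases.

*Case 1: $S>2C_3(1+L)$.* Then $[u]_\alpha\le CS$. Choose $\delta$ and $x_0$ with $(u_\delta-u)(x_0)\ge\frac34S\delta^\alpha$. On $\{d\ge\delta\}$ put
$$w=\frac{u_\delta-u}{S\delta^\alpha}-\frac12,\qquad A=\frac{dd^cu_\delta}{S\delta^\alpha},\qquad U=\{w>0\}\Subset\{d>\delta\}.$$
Then $w(x_0)\ge\frac14$ and $[w]_\alpha\le C\delta^{-\alpha}$. The form $A$ is closed and $m$-positive.

Green's formula and $\Delta u\ge0$ give, for $s\le\delta$,
$$\partial_su_s\le Cs\,\Delta u_s\le Cs(\delta/s)^{2n}\Delta u_\delta.$$
Let $\theta=4^{-1/\alpha}$. On $U$ we obtain
$$\tfrac14S\delta^\alpha\le u_\delta-u_{\theta\delta}\le C\delta^2\Delta u_\delta.$$
So $\operatorname{tr}A\ge c\delta^{-2}$ on $U$. Since $A-dd^cw=dd^cu/(S\delta^\alpha)$, Proposition 3.1 gives $S^m\le C\|f\|_p$.

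*Case 2: $S\le2C_3(1+L)$.* We may assume $L\ge1$, so that $[u]_\alpha\le CL$. Choose $\xi$ and $x_0$ with $(h_\xi-u)(x_0)\ge\frac34L\delta^\alpha$, where $\delta=|\rho(x_0)|>0$. Put $\gamma=(1+\alpha)/2$ and $s=|\rho|/\delta$, and define
$$w=\frac{h_\xi-u}{L\delta^\alpha}-\frac{1+s^\gamma}4,\qquad A=dd^c\Big(\frac{h_\xi}{L\delta^\alpha}-\frac{s^\gamma}4\Big),\qquad U=\{w>0\}.$$
Then $w(x_0)\ge\frac14$. Since $w\le s^\alpha-(1+s^\gamma)/4$, we have $C^{-1}\le s\le C$ on $\overline U$. It follows that $[w]_\alpha\le C\delta^{-\alpha}$ there.

The form
$$dd^c(-|\rho|^\gamma)=\gamma|\rho|^{\gamma-2}\big(|\rho|\,dd^c\rho+(1-\gamma)\,i\partial\rho\wedge\bar\partial\rho\big)$$
is $m$-positive, with trace at least $c|\rho|^{\gamma-2}$. So $A$ is closed and $m$-positive, and $\operatorname{tr}A\ge c\delta^{-2}$ on $U$. Since $A-dd^cw=dd^cu/(L\delta^\alpha)$, Proposition 3.1 gives $L^m\le C\|f\|_p$.

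In both cases $[u]_\alpha\le C$. ∎

## 7. Proof of Theorem C

The examples are of Pogorelov type; compare [P, GKZ] for $m=n$. Let $\mathbb B$ be the unit ball. Until the last paragraph, eigenvalues are taken with respect to $\beta$.

*Step 1: a model family.* Write $z=(z_1,z')$. Let $r>0$ be small, and take either $\kappa=0$ and $N\ge1$, or $0<\kappa\le1$ and $N=2$. Define
$$e^{\phi(z')}=(r^4+|z'|^2)^\kappa(r^2+|z'|^2)^N,\qquad \delta^2=e^{\phi(0)},\qquad P=\log(|z_1|^2+e^\phi).$$
Then $P$ is smooth and psh, and $P(\delta,0)-P(0)=\log2$. Constants below may depend on $N$, but not on $r$ or $\kappa$.

Put
$$Q=\frac\kappa{r^4+|z'|^2}+\frac1{r^2+|z'|^2}.$$
On $\mathbb B$ we have $|dd^c\phi|+|\partial\phi|^2\le CQ$ and $Q\le Ce^{-\phi}$. In particular, $P$, $\partial P$ and $dd^cP$ are uniformly bounded on $\{\frac12\le|z|\le1\}$.

With $s=e^\phi/(|z_1|^2+e^\phi)$ and $\eta=dz_1-z_1\partial\phi$, direct computation gives
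$$dd^cP=s\,dd^c\phi+s^2e^{-\phi}\,i\eta\wedge\bar\eta.$$
Since $|\eta|^2\le C/s$, the largest eigenvalue is at most $Cse^{-\phi}$, and the others are at most $CsQ$. Thus
$$H(dd^cP)\le Cs^me^{-\phi}Q^{m-1}. \tag{7.1}$$
For $p<\infty$, integrating first in $z_1$ gives
$$\|H(dd^cP)\|_{L^p(\mathbb B)}^p\le C\delta^{2-2p}I,\qquad I=\int_{\mathbb C^{n-1}}Q^{(m-1)p}\,(e^\phi/\delta^2)^{1-p}\,dV. \tag{7.2}$$

*Step 2: choice of amplitude.* We find parameters and $\varepsilon>0$ such that $\|H(\varepsilon\,dd^cP)\|_{L^p(\mathbb B)}$ stays bounded, $\varepsilon|\log\delta|\to0$, and $\varepsilon\delta^{-\gamma}\to\infty$.

Suppose that $\gamma>\alpha_*$. Take $\kappa=0$, so that $\delta=r^N$. Scaling gives $I=Cr^{2(n-1)-2(m-1)p}$. The integral converges because $(m-1)p+N(p-1)\ge mp-1>n-1$. We may therefore take $\varepsilon=\delta^{\alpha_N}$, where
$$\alpha_N=\frac2m\Big[1-\frac1p+\frac1N\Big(m-1-\frac{n-1}p\Big)\Big].$$
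For $p=\infty$ the same choice works by (7.1). Now $\alpha_1=2-\frac{2n}{mp}$, and $\alpha_N\to\frac2m(1-\frac1p)$ as $N\to\infty$. Fix $N$ with $\alpha_N<\gamma$, and let $r\to0$.

Suppose that $p=p_c$ and $\gamma=\alpha_*$. Since $p_c>n/m$, we have $m<n$, and so $n\ge3$. Take $N=2$. As $(m-1)p=n-1$, the substitutions $z'=r^2y$ and $z'=ry$ for the two terms of $Q$ give
$$I\le C\kappa^{n-1}\!\int\frac{dV(y)}{(1+|y|^2)^{n-1+\kappa(p-1)}}+C\!\int\frac{(1+|y|^2/r^2)^{-\kappa(p-1)}}{(1+|y|^2)^{n-1+2(p-1)}}\,dV(y).$$
The first term is at most $C\kappa^{n-2}$. For fixed $\kappa>0$, the second tends to $0$ with $r$, by dominated convergence. Hence $I\le C\kappa^{n-2}$ when $r$ is small in terms of $\kappa$. By (7.2) we may take
$$\varepsilon=\kappa^{-(n-2)/(mp)}\delta^{\alpha_*}.$$
Let $\kappa\to0$, with $r\to0$ sufficiently fast.

*Step 3: cutting off.* Fix a smooth convex nondecreasing function $q$ that is constant on $(-\infty,\frac14]$ and satisfies $q(t)=t$ for $t\ge\frac12$. Fix $\zeta\in C_c^\infty(\mathbb B)$ equal to $1$ on $\{|z|^2\le\frac12\}$. Put
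$$b=q(|z|^2)-|z|^2+\varepsilon\zeta P\in C_c^\infty(\mathbb B).$$
For small $\varepsilon$ the form $\beta+dd^cb$ is nonnegative. It equals $\varepsilon\,dd^cP$ on $\{|z|\le\frac12\}$ and is uniformly bounded elsewhere. Also $b(\delta,0)-b(0)=\varepsilon\log2-\delta^2$. So we obtain functions $b$ with
$$\beta+dd^cb\ge0,\qquad \|b\|_\infty+\|H(\beta+dd^cb)\|_{L^p(\mathbb B)}\le C,$$
and with $[b]_\gamma$ arbitrarily large.

*Step 4: superposition.* Take disjoint balls $B(a_k,r_k)$ inside a small ball. Choose functions $b_k$ as above with $r_k^{2-\gamma}[b_k]_\gamma\to\infty$. The series
$$b_\infty(z)=\sum_kr_k^2\,b_k\Big(\frac{z-a_k}{r_k}\Big)$$
converges uniformly, and $b_\infty\notin C^\gamma$.

Since $\sum r_k^{2n}<\infty$, the Hessian densities of $|z|^2$ plus the partial sums converge in $L^1$ to some $f\in L^p$. The Hessian operator is continuous under uniform convergence, so $u=|z|^2+b_\infty$ has density $f$. This proves the statement for domains.

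On a Kähler manifold, choose coordinates in which $\omega$ has a local potential $|z|^2+O(|z|^3)$. Cutting off the cubic error on a small ball gives $u_0\in C^\infty(X)$ with $\omega_{u_0}>0$ on $X$ and $\omega_{u_0}=\beta$ near the origin. Place the balls there, and take $u=u_0+b_\infty$. For nonnegative forms, the values of $\sigma_m$ with respect to $\omega$ and to $\beta$ are comparable. Hence $u$ solves (1.1) with a density in $L^p$, and $u\notin C^\gamma$. ∎

## References

[B] Z. Błocki, Weak solutions to the complex Hessian equation, *Ann. Inst. Fourier* 55 (2005).

[BKPZ] L. Baracco, T. V. Khanh, S. Pinton, G. Zampieri, Hölder regularity of the solution to the complex Monge–Ampère equation with $L^p$ density, *Calc. Var. PDE* 55 (2016).

[Ch] M. Charabati, Modulus of continuity of solutions to complex Hessian equations, *Internat. J. Math.* 27 (2016).

[CKNS] L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* 38 (1985).

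[CX] J. Cheng, Y. Xu, Regularization of $m$-subharmonic functions and Hölder continuity, *Calc. Var. PDE* (2024).

[D+] J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Kołodziej, A. Zeriahi, Hölder continuous solutions to Monge–Ampère equations, *J. Eur. Math. Soc.* 16 (2014).

[DK1] S. Dinew, S. Kołodziej, A priori estimates for complex Hessian equations, *Anal. PDE* 7 (2014).

[DK2] S. Dinew, S. Kołodziej, Liouville and Calabi–Yau type theorems for complex Hessian equations, *Amer. J. Math.* 139 (2017).

[DP] Hölder regularity of Dirichlet problem for the complex Monge–Ampère equation, arXiv:2509.11329.

[G] L. Gårding, An inequality for hyperbolic polynomials, *J. Math. Mech.* 8 (1959).

[GKZ] V. Guedj, S. Kołodziej, A. Zeriahi, Hölder continuous solutions to Monge–Ampère equations, *Bull. London Math. Soc.* 40 (2008).

[GPT] B. Guo, D. H. Phong, F. Tong, On $L^\infty$ estimates for complex Monge–Ampère equations, *Ann. of Math.* 198 (2023).

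[HMW] Z. Hou, X.-N. Ma, D. Wu, A second order estimate for complex Hessian equations on a compact Kähler manifold, *Math. Res. Lett.* 17 (2010).

[K1] S. Kołodziej, The complex Monge–Ampère equation, *Acta Math.* 180 (1998).

[K2] S. Kołodziej, Hölder continuity of solutions to the complex Monge–Ampère equation with the right-hand side in $L^p$: the case of compact Kähler manifolds, *Math. Ann.* 342 (2008).

[KN] S. Kołodziej, N. C. Nguyen, Weak solutions of complex Hessian equations on compact Hermitian manifolds, *Compos. Math.* 152 (2016).

[Li] S.-Y. Li, On the Dirichlet problems for symmetric function equations of the eigenvalues of the complex Hessian, *Asian J. Math.* 8 (2004).

[LPT] C. H. Lu, T.-T. Phung, T.-D. Tô, Stability and Hölder regularity of solutions to complex Monge–Ampère equations on compact Hermitian manifolds, *Ann. Inst. Fourier* 71 (2021).

[Lu] H. C. Lu, Solutions to degenerate complex Hessian equations, *J. Math. Pures Appl.* 100 (2013).

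[MA] Hölder estimates for complex Monge–Ampère equations with $L^p$ densities on Kähler manifolds, arXiv:2612.17031.

[N1] N. C. Nguyen, Hölder continuous solutions to complex Hessian equations, *Potential Anal.* 41 (2014).

[N2] N. C. Nguyen, The complex Monge–Ampère type equation on compact Hermitian manifolds and applications, *Adv. Math.* 286 (2016).

[P] S. Pliś, A counterexample to the regularity of the degenerate complex Monge–Ampère equation, *Ann. Polon. Math.* 86 (2005).

[Sz] G. Székelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, *J. Differential Geom.* 109 (2018).

[TWWY] V. Tosatti, Y. Wang, B. Weinkove, X. Yang, $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry, *Calc. Var. PDE* 54 (2015).

[Xu] Y. Xu, Regularization and Hölder continuity for complex Hessian equations on Hermitian manifolds, arXiv:2608.15552.
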